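\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\widetilde{\mathcal{C}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\lead}{\operatorname{lead}}

\title{Free groups of strongly invertible knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
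We prove that strongly invertible knots with linearly independent $\eta$-polynomials satisfy no relations in Sakuma's equivariant concordance group: they are a basis of a free subgroup. For example, the trefoil and the figure-eight knot generate a free group of rank two, and the twist knots generate a free group of infinite rank. This answers a question of Dai, Mallick and Stoffregen. More generally, every class with a nonzero Milnor invariant generates a free group of rank two together with all but at most one of the twist knots. It follows that Milnor invariants vanish on the center, and on every amenable normal subgroup. We also obtain free subgroups of the cobordism group of $\theta$-curves and of the concordance group of two-component string links.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A \emph{strongly invertible knot} is a knot $K\subset S^3$ together with an orientation preserving involution $\tau$ of $S^3$ that preserves $K$ and fixes exactly two of its points. The fixed set of $\tau$ is an unknotted circle, the \emph{axis}, and $K$ cuts it into two arcs. Choosing one of these arcs and orienting it makes $(K,\tau)$ \emph{directed}. Sakuma \cite{Sak} showed that directed strongly invertible knots, up to equivariant concordance, form a group $\C$ under equivariant connected sum. The summands of such a sum are strung along the axis in a definite order, and there is no evident way to move one past another.

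Much recent work on equivariant knots has gone into understanding $\C$. Mallick \cite{Mal} studied the action of $\tau$ on the knot Floer complex and identified it with the action on large surgeries. Dai, Mallick and Stoffregen \cite{DMS} used this action to map $\C$ to a group of local equivalence classes. Other invariants come from Donaldson's theorem \cite{BI} and from the Blanchfield form \cite{MP}. The most basic structural problem is to decide how far $\C$ is from being commutative, and \cite{DMS} raises the question of whether it contains a nonabelian free group. Di Prisa \cite{DP} proved that $\C$ is not abelian, and Di Prisa and Framba \cite{DPF} proved that it is not solvable. To our knowledge, the question about free subgroups has remained open.

In this article we answer it. In fact, we show that the simplest knots already generate free groups, and that this can be read off from the oldest abelian invariant of $\C$.

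\subsection{A criterion for freeness}

The invariant is a Laurent polynomial
\[
\eta_K(t)=\sum_{k\geq1}n_k(K)\,(t^k+t^{-k}-2).
\]
To define it, pass to the quotient by $\tau$, where $K$ becomes an arc with its ends on the axis. Lift this arc to the infinite cyclic cover of the complement of the axis and close it up. Then $n_k(K)$ is the linking number of the resulting curve with its $k$-th translate. This is a variant of Sakuma's $\eta$-polynomial \cite{Sak}, which uses the boundary of a band along the arc in place of the arc itself. It does not depend on the direction, and it is easily computed from a diagram (Subsection~\ref{etasec}).

We write $\gamma_1G=G$ and $\gamma_{r+1}G=[G,\gamma_rG]$ for the lower central series of a group $G$.

\begin{theorem}\label{main}
Let $\{K_i\}_{i\in I}$ be directed strongly invertible knots whose polynomials $\eta_{K_i}$ are linearly independent. Then the $K_i$ freely generate a free subgroup $\mathsf F$ of $\C$. Moreover, $\mathsf F\cap\gamma_r\C=\gamma_r\mathsf F$ for every $r$.
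\end{theorem}

In particular, two knots can commute in $\C$ only if their $\eta$-polynomials are linearly dependent.

\subsection{Twist knots}

For $m\geq1$, let $W_m$ be the alternating twist knot with $m$ half twists. Thus $W_1,W_2,W_3,W_4$ are $3_1,4_1,5_2,6_1$. We give $W_m$ the strong inversion whose axis runs lengthwise through the $m$ half twists (see Section~\ref{computation}), and any direction.

\begin{theorem}\label{twist}
The twist knots $W_1,W_2,W_3,\dots$ freely generate a free subgroup of $\C$ of infinite rank. The two strong inversions of the stevedore knot $6_1$ freely generate a free subgroup of rank two.
\end{theorem}

Here are some special cases.
\begin{itemize}
\item No nontrivial reduced word in the trefoil and the figure-eight knot is equivariantly slice.
\item The $n!$ ways of ordering the summands of $W_1\#\cdots\#W_n$ give $n!$ different elements of $\C$, all with the same underlying knot.
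\item The stevedore knot is ribbon, so the kernel of the forgetful map from $\C$ to the classical concordance group contains a nonabelian free group. Its generators are the two involutions that give rise to the corks discussed in \cite{DHM,Mal}.
\end{itemize}

\subsection{The structure of the group}

The quotient of $K$ and the axis by $\tau$ is a $\theta$-curve. Let $\M\subset\C$ be the normal subgroup of classes for which all Milnor invariants of this $\theta$-curve vanish (Definition~\ref{defM}). It is contained in the kernel of $\eta$. The next theorem shows that every class outside $\M$ lies in many free subgroups, whether or not its $\eta$-polynomial vanishes.

\begin{theorem}\label{general}
Let $K\in\C$ be a class that does not lie in $\M$. Then for all $m\geq1$, with at most one exception, $K$ and $W_m$ freely generate a free group of rank two. This free group injects into $\C/\M$.
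\end{theorem}

\begin{corollary}\label{structure}
\leavevmode
\begin{enumerate}
\item Every normal subgroup of $\C$ is either contained in $\M$ or contains a nonabelian free group. In particular, $\M$ contains the center and every amenable normal subgroup.
\item Every successive quotient of the lower central series of $\C$, and of its derived series, has infinite rank.
\item The reduced $C^*$-algebra of $\C/\M$ is simple.
\end{enumerate}
\end{corollary}

\subsection{String links and $\theta$-curves}

The string link concordance group on three or more strands contains free groups because it contains the pure braid group. On two strands the pure braid group is infinite cyclic, and even noncommutativity takes work to detect \cite{MY}. The cobordism group of $\theta$-curves \cite{Tan} is a quotient of the two-strand group. Our proof applies to both.

\begin{corollary}\label{stringlinks}
The cobordism group of $\theta$-curves and the concordance group of two-component string links each contain a free group of infinite rank.
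\end{corollary}

\subsection{The method and earlier work}

We use the classical Artin representation of a string link on the nilpotent quotients of a free group \cite{Sta,HL}, which is equivalent to its Milnor invariants. The idea of studying $\C$ through string links and their Milnor invariants is due to Di Prisa and Framba \cite{DPF}. Linking numbers in the infinite cyclic cover were introduced by Kojima and Yamasaki \cite{KY}, and Cochran \cite{Coc} showed that they package an infinite sequence of link concordance invariants.

Milnor invariants are usually organized by their length. We filter them instead by the number of indices that refer to the knot, and treat all indices that refer to the axis at once. Because the axis is unknotted, the terms of this filtration are Laurent polynomials, and not just power series. A Laurent polynomial has a top-degree term. The main observation is that these top terms multiply by concatenation, so that the top term of a product records the order of its factors.

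The filtration is the analog of the depth filtration studied by Ihara \cite{Iha} and Goncharov \cite{Gon}. In their settings the operators of depth one satisfy quadratic relations. Proposition~\ref{freealgebra} shows that with Laurent polynomial coefficients there are no relations.

\subsection{Organization}

Section~\ref{invariants} defines $\eta$ and the Artin representation of $\C$. In Section~\ref{cover} we lift the representation to the infinite cyclic cover. Section~\ref{freeness} contains the argument with top terms and the proof of Theorem~\ref{main}. In Section~\ref{computation} we compute examples and prove Theorem~\ref{twist}. The remaining results are proved in Section~\ref{structuresec}.

\section{Invariants of the quotient}\label{invariants}

We work in the smooth category, with integer coefficients unless stated otherwise.

\subsection{The quotient $\theta$-curve}\label{quotient}

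We follow the conventions of \cite{Sak,BI}. Let $(K,\tau)$ be a directed strongly invertible knot. By \cite{Wal} we may take $\tau$ to be a rotation. Write $h$ for the chosen half of the axis, $p$ and $q$ for its initial and terminal points, and $h'$ for the other half. The sum $K\#K'$ is formed by removing standard invariant balls around $q$ and around the initial point of $K'$, and gluing so that the chosen half-axes join up.

An \emph{equivariant concordance} from $K_0$ to $K_1$ consists of a concordance $C\subset S^3\times I$ and an involution of $S^3\times I$ that preserves $C$ and extends the given involutions. The involution need not be a product. By Smith theory its fixed set is an annulus. The involution acts on $C$ as a reflection, so $C$ meets this annulus in two arcs, each running from one end of $S^3\times I$ to the other. We require that one arc join $p_0$ to $p_1$, that the other join $q_0$ to $q_1$, and that $h_0$ and $h_1$ lie in the same one of the two disks into which the arcs cut the annulus.

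The quotient $S^3/\tau$ is again $S^3$. The image of $K$ is an arc $e$ from $p$ to $q$, and $h\cup h'\cup e$ is a $\theta$-curve in which $h\cup h'$ is unknotted. Removing balls around $p$ and $q$ leaves three strands in $S^2\times I$. Let $E$ be their exterior. Its boundary consists of three annuli and two pairs of pants, $P_-$ near $p$ and $P_+$ near $q$. Connected sum corresponds to stacking these exteriors.

The exterior of $h\cup h'$ is a solid torus
\[
\T=D^2\times\R/\Z,
\]
and $E$ is the exterior of the properly embedded arc $e$ in $\T$. Let $T$ be the deck transformation of $D^2\times\R$ that raises the height by one.

\subsection{The polynomial}\label{etasec}

Choose a lift $\tilde e$ of $e$ to $D^2\times\R$. Attach a collar to $D^2$. Join the ends of $\tilde e$ by an arc over this collar whose projection to the plane is embedded, and call the resulting closed curve $J$. For $k\neq0$ put
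\[
n_k=\lk(J,T^kJ).
\]
Then $n_k=n_{-k}$, and $n_k=0$ for large $k$. We define $\eta_K$ from these numbers as in the introduction.

Suppose that the projection of $e$ to $D^2$ has only transverse double points. At a double point $z$, the two branches of $\tilde e$ differ in height by some $\delta(z)>0$, which is not an integer. Let $\epsilon(z)=\pm1$ be the sign of the crossing, with the higher branch regarded as the overstrand.

\begin{lemma}\label{formula}
For $k\geq1$ we have
\[
n_k=\sum_{z\,:\,\delta(z)>k}\epsilon(z).
\]
In particular, $\eta_K$ does not depend on the direction.
\end{lemma}

\begin{proof}
Push the projection of $T^kJ$ slightly off that of $J$, and count with signs the crossings at which $J$ passes over $T^kJ$. Each double point $z$ gives two crossings. At one of them the lower branch of $J$ meets the upper branch of $T^kJ$, and $J$ passes under. At the other the upper branch of $J$ meets the lower branch of $T^kJ$. There $J$ passes over exactly when $\delta(z)>k$, and then the sign is $\epsilon(z)$. The closing arc contributes no crossings. The formula does not involve the direction.
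\end{proof}

\subsection{The Artin representation}

We use the following theorem of Stallings \cite{Sta}: a homomorphism $G\to G'$ that is an isomorphism on $H_1$ and onto on $H_2$ induces isomorphisms $G/\gamma_rG\to G'/\gamma_rG'$ for all $r$. It applies in particular to the map on fundamental groups induced by a homology equivalence of connected spaces.

Fix an oriented pair of pants $P$ with boundary circles labeled $h$, $e$, $h'$ and a basepoint on the first. Its fundamental group $F$ is free on loops $x$ and $y$, where $x$ is the circle $h$, the loop $y$ goes around $e$, and $xy$ goes around $h'$. Orient $P_\pm$ as levels of $S^2\times I$, and identify them with $P$ preserving orientations and labels. Join their basepoints by an arc in the annulus around $h$. This gives homomorphisms
\[
i_\pm\colon F\to\pi_1(E).
\]
The inclusions $P_\pm\to E$ are homology equivalences, so $\varphi_K=i_-^{-1}i_+$ is an automorphism of $F/\gamma_rF$ for every $r$. The three annuli in $\partial E$ show that
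\begin{equation}\label{special}
\varphi_K(x)=x,\qquad \varphi_K(y)=\lambda y\lambda^{-1},\qquad \varphi_K(xy)=\mu\, xy\,\mu^{-1}.
\end{equation}
Here $\lambda$ and $\mu$ are longitudes of $e$ and $h'$, closed up through $P_\pm$ and along the chosen arc.

The identifications of $P_\pm$ with $P$ are unique up to isotopy and boundary twists. Changing them, or changing the arc, composes $\varphi_K$ with conjugation by a power of $x$. Such conjugations commute with $\varphi_K$. We remove the ambiguity by requiring that the exponent sum of $x$ in $\lambda$ be zero. This condition can be read off from $\varphi_K(y)$ modulo $\gamma_3F$.

Let $\Rr=\Z\langle\langle X,Y\rangle\rangle$ be the ring of noncommutative power series, and embed $F$ in its units by $x=1+X$ and $y=1+Y$. The group $\gamma_rF$ maps to elements congruent to $1$ modulo degree $r$. Hence the automorphisms above assemble to a continuous automorphism of $\Rr$, which we also call $\varphi_K$.

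\begin{proposition}\label{artin}
The assignment $K\mapsto\varphi_K$ is a homomorphism $\C\to\operatorname{Aut}(\Rr)$.
\end{proposition}

\begin{proof}
Stacking exteriors composes the automorphisms and preserves the normalization. So $\varphi_{K\#K'}=\varphi_K\varphi_{K'}$.

Now suppose that $K_0$ and $K_1$ are equivariantly concordant, and let $Q$ be the quotient of $S^3\times I$ by the involution. It is a $4$-manifold with boundary $S^3\sqcup S^3$. It is simply connected because the involution has a fixed point, so $H_2(Q)$ is torsion-free. The transfer shows that $H_2(Q;\Q)=0$. Thus $Q$ has the homology of $S^3\times I$.

The images in $Q$ of the fixed annulus and of the concordance form three disks, which meet along the two arcs described in Subsection~\ref{quotient}. Remove regular neighborhoods of the two arcs. What remains has the homology of $S^2$, carried by a linking sphere of either arc. Now remove neighborhoods of the three disks, and call the result $V$. It contains the exteriors $E_0$ and $E_1$, and two products $P_\pm\times I$ that join their ends. By Mayer--Vietoris, $H_*(V,P_\pm)=0$. So the inclusions of $P_\pm$, $E_0$ and $E_1$ into $V$ are all homology equivalences.

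The circle bundle over the disk containing $h_0$ and $h_1$ is trivial. A section of it gives basepoint arcs for $E_0$ and $E_1$ that are homotopic in $V$, with their ends moving along $P_\pm\times I$. Use these arcs, and identifications with $P$ that are constant along $P_\pm\times I$. By Stallings' theorem, the automorphisms defined by $E_0$ and by $E_1$ both equal the one defined by the two maps $F\to\pi_1(V)$. They therefore remain equal after normalization.
\end{proof}

\begin{definition}\label{defM}
The subgroup $\M\subset\C$ is the kernel of $K\mapsto\varphi_K$.
\end{definition}

\begin{remark}\label{theta}
This subsection did not use that $h\cup h'$ is unknotted. The same construction defines a homomorphism on the cobordism group of $\theta$-curves.
\end{remark}

\section{The infinite cyclic cover}\label{cover}

We now use that the axis is unknotted. We need three standard properties of the Magnus expansion $g_i\mapsto1+\xi_i$ of a free group with basis $\{g_i\}$; see \cite[Chapter 5]{MKS}. It is injective. An element lies in $\gamma_r$ exactly when its expansion is $1$ modulo terms of degree at least $r$. The lowest nonconstant term of the expansion of a nontrivial element is a Lie polynomial in the $\xi_i$.

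\subsection{A subring of the Magnus ring}

For $k\in\Z$ put
\[
u_k=x^kYx^{-k}\in\Rr.
\]
We call a product $u_{k_1}\cdots u_{k_r}$ a \emph{word} of length $r$, and also denote it by $(k_1,\dots,k_r)$.

\begin{lemma}\label{independent}
The words are linearly independent in $\Rr$.
\end{lemma}

\begin{proof}
A word of length $r$ has degree $r$ in $Y$. Identify the part of $\Rr$ of degree $r$ in $Y$ with $\Z[[X_0,\dots,X_r]]$, by sending $X^{a_0}YX^{a_1}\cdots YX^{a_r}$ to $X_0^{a_0}\cdots X_r^{a_r}$. Then $(k_1,\dots,k_r)$ becomes
\[
(1+X_0)^{k_1}(1+X_1)^{k_2-k_1}\cdots(1+X_r)^{-k_r}.
\]
These are distinct Laurent monomials in the variables $1+X_i$.
\end{proof}

Let $\A_r$ be the group of \emph{finite} linear combinations of words of length $r$, and put
\[
\A=\prod_{r\geq0}\A_r\subset\Rr,\qquad \A_{\geq r}=\prod_{s\geq r}\A_s.
\]
Then $\A$ is a subring. From now on, \emph{degree} refers to this grading. Conjugation by $x$ acts on $\A$ as the shift $u_k\mapsto u_{k+1}$, which we also denote by $T$.

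Let $N\subset F$ be the kernel of the exponent sum of $x$. It is free on the elements $y_k=x^kyx^{-k}=1+u_k$. By Lemma~\ref{independent}, its inclusion into $\A$ is its Magnus expansion.

\begin{proposition}\label{laurent}
There is an element $\lambda\in1+\A_{\geq1}$ such that
\[
\varphi_K(u_k)=T^k(\lambda u_0\lambda^{-1})\quad\text{for all }k,
\]
and whose term of degree one is
\[
\pm\sum_{k\geq1}n_k(K)\,(u_k+u_{-k}).
\]
In particular, $\varphi_K$ preserves $\A$. Modulo any $\A_{\geq s}$, the element $\lambda$ comes from $N$, and the equations \eqref{special} hold for some $\mu\in N$.
\end{proposition}

\begin{proof}
Let $\tilde E$ and $\tilde P_\pm$ be the preimages of $E$ and $P_\pm$ in $D^2\times\R$. Then $\pi_1(\tilde P_\pm)=N$. Filling in the lifts of $e$ turns $\tilde E$ into $D^2\times\R$, and turns $\tilde P_\pm$ into a strip. Both are contractible. By Mayer--Vietoris, the inclusions $\tilde P_\pm\to\tilde E$ are homology equivalences.

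Write $\pi=\pi_1(E)$ and $\tilde\pi=\pi_1(\tilde E)$. By Stallings' theorem, $i_\pm$ induce isomorphisms $N/\gamma_sN\to\tilde\pi/\gamma_s\tilde\pi$. Since $F/N=\pi/\tilde\pi=\Z$, they also induce isomorphisms
\[
F/\gamma_sN\longrightarrow\pi/\gamma_s\tilde\pi.
\]
So $i_-^{-1}i_+$ is defined on $F/\gamma_sN$, and it satisfies \eqref{special} there. It induces $\varphi_K$ on $F/\gamma_sF$.

By our normalization, the longitude of $e$ lies in $\tilde\pi$. It is therefore represented by an element $\lambda_s\in N$, and $\lambda_{s+1}\equiv\lambda_s$ modulo $\gamma_sN$. As $\gamma_sN\subset1+\A_{\geq s}$, the elements $\lambda_s$ converge to some $\lambda\in1+\A_{\geq1}$, and $\varphi_K(y)=\lambda y\lambda^{-1}$ in $\Rr$. Since $\varphi_K$ fixes $x$, this gives the formula for $\varphi_K(u_k)$. We can arrange that $\mu\in N$ by multiplying it on the right by a power of $xy$.

The degree one term of $\lambda$ is the class of the lifted longitude in $H_1(\tilde E)$. This group has a basis consisting of the meridians of the lifts of $e$, and the coordinates of a curve are its linking numbers with the translates of $J$. The lifted longitude is parallel to $J$. So for $k\neq0$ the coefficient of $u_k$ is $n_k$, up to a sign that does not depend on $k$. We choose the framing of $e$ so that the coefficient of $u_0$ is zero.
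\end{proof}

\subsection{The leading derivation}

For $w\in\A_r$ with $r\geq1$, let $D_w$ be the derivation of $\A$ given by
\[
D_w(u_k)=[T^kw,u_k].
\]
It raises degrees by $r$.

Suppose that $K\notin\M$, so that $\lambda\neq1$. Let $w_K$ be the lowest nonconstant term of $\lambda$, and let $r$ be its degree. Put $D_K=D_{w_K}$. By Proposition~\ref{laurent},
\begin{equation}\label{expansion}
\varphi_K=1+D_K+(\text{terms that raise degree by more than }r)
\end{equation}
as an operator on $\A$.

The element $w_K$ is a Lie polynomial in the $u_k$, and it is not a multiple of $u_0$. So it is not a polynomial in $u_0$, and hence it does not commute with $u_0$. Thus $D_K\neq0$. By \eqref{expansion}, $D_K$ depends only on $\varphi_K$.

Order the words of each length lexicographically, using the usual order on $\Z$. For nonzero $f\in\A_s$, let $\lead(f)$ be the largest word that occurs in $f$. It exists because $f$ is a finite sum.

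\begin{lemma}\label{positive}
If $K\notin\M$, then the first letter of $\lead(w_K)$ is positive.
\end{lemma}

If $\eta_K\neq0$, this is clear from Proposition~\ref{laurent}. Only that case is needed for Theorem~\ref{main}.

\begin{proof}
Write $w=w_K$, and work modulo $\A_{\geq r+2}$. The equations \eqref{special} give $x\lambda y\lambda^{-1}=\mu xy\mu^{-1}$, that is,
\[
(\lambda y\lambda^{-1})\,\mu=(T^{-1}\mu)\,y.
\]
We have $\lambda y\lambda^{-1}=y+[w,u_0]$. So
\[
[w,u_0]=(T^{-1}\mu)\,y-y\,\mu.
\]
The left side is nonzero, so $\mu\neq1$. If $\nu\in\A_j$ is the lowest nonconstant term of $\mu$, then the right side has lowest term $T^{-1}\nu-\nu$. This is nonzero, because $\nu$ is a finite sum. Hence $j=r+1$ and
\[
[w,u_0]=T^{-1}\nu-\nu.
\]
It follows that the coefficients of $[w,u_0]$ sum to zero along each $T$-orbit of words.

Suppose that no positive letter occurs in $w$. Then every word in $[w,u_0]$ has largest letter $0$. Each $T$-orbit contains only one such word. So $[w,u_0]=0$, a contradiction.

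Therefore some multihomogeneous component of $w$ involves a positive letter. This component is a Lie polynomial. The largest word of a nonzero Lie polynomial is a Lyndon word for the reversed order of the letters \cite[Theorem 5.1]{Reu}, so it begins with its largest letter. Thus some word of $w$ begins with a positive letter, and so does $\lead(w)$.
\end{proof}

\section{The freeness criterion}\label{freeness}

\subsection{Top terms}

Call a nonzero $w\in\A_r$ \emph{positive} if $\lead(w)$ begins with a positive letter.

\begin{lemma}\label{top}
Let $w\in\A_r$ be positive, with $\lead(w)=(k_1,\dots,k_r)$. Let $f\in\A_s$ be nonzero, where $s\geq1$, with $\lead(f)=(j_1,\dots,j_s)$. Then $D_wf\neq0$, and
\[
\lead(D_wf)=(k_1+j_1,\dots,k_r+j_1,\ j_1,\dots,j_s).
\]
Its coefficient is the product of the leading coefficients of $w$ and $f$.
\end{lemma}

\begin{proof}
First let $f=U$ be a single word, with first letter $j_1$. By the Leibniz rule,
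\[
D_wU=(T^{j_1}w)\,U+(\text{words that begin with }j_1).
\]
Since $k_1>0$, the largest word on the right is
\[
\Phi(U)=\bigl(T^{j_1}\lead(w)\bigr)\,U,
\]
and its coefficient is the leading coefficient of $w$.

The map $\Phi$ is strictly increasing on words of length $s$. Indeed, let $U>U'$. If $U$ has the larger first letter, then so does $\Phi(U)$. Otherwise $\Phi$ adds the same prefix to both words. So for general $f$, the word $\Phi(\lead f)$ is larger than every other word that appears, and it does not cancel.
\end{proof}

It is convenient to record words by their successive differences. Put
\[
\Delta(j_1,\dots,j_s)=(j_1-j_2,\dots,j_{s-1}-j_s).
\]
We regard this as an element of the free monoid $\Z^*$ of finite sequences of integers.

\begin{definition}
The \emph{code} of a positive element $w$ with $\lead(w)=(k_1,\dots,k_r)$ is
\[
c(w)=\Delta(k_1,\dots,k_r,0)\in\Z^*.
\]
For $K\notin\M$ we write $c(K)=c(w_K)$. This is defined by Lemma~\ref{positive}.
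\end{definition}

Lemma~\ref{top} says that $\Delta(\lead(D_wf))$ is the concatenation of $c(w)$ and $\Delta(\lead f)$. By induction,
\begin{equation}\label{concatenate}
\Delta\bigl(\lead(D_{w_1}D_{w_2}\cdots D_{w_n}u_0)\bigr)=c(w_1)\,c(w_2)\cdots c(w_n).
\end{equation}

We say that operators on $\A$ are \emph{independent} if they satisfy no nonzero noncommutative polynomial identity with integer coefficients.

\begin{proposition}\label{freealgebra}
Let $\{w_i\}$ be positive elements whose codes freely generate a free submonoid of $\Z^*$. Then the derivations $D_{w_i}$ are independent. In particular, the derivations
\[
D_d=D_{u_d+u_{-d}},\qquad d\geq1,
\]
are independent.
\end{proposition}

\begin{proof}
Apply the monomials in the $D_{w_i}$ to $u_0$. By \eqref{concatenate}, the results are nonzero homogeneous elements with pairwise distinct leading words. They are therefore linearly independent. The code of $u_d+u_{-d}$ is the one-term sequence $(d)$, which gives the last statement.
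\end{proof}

\subsection{From derivations to knots}

Let $\Gamma_r\subset\C$ consist of the classes $K$ for which $\varphi_K-1$ raises degrees in $\A$ by at least $r$. These are subgroups, with $\Gamma_1=\C$ and $[\Gamma_r,\Gamma_s]\subset\Gamma_{r+s}$. In particular, $\gamma_r\C\subset\Gamma_r$.

\begin{proposition}\label{magnus}
Let $\{K_i\}$ be classes outside $\M$ whose derivations $D_{K_i}$ are independent. Then the $K_i$ freely generate a free subgroup $\mathsf F\subset\C$, and $\mathsf F\cap\M$ is trivial. If every $w_{K_i}$ has degree one, then $\mathsf F\cap\Gamma_r=\gamma_r\mathsf F$ for all $r$.
\end{proposition}

\begin{proof}
Let $g$ be a nontrivial element of the abstract free group on symbols $g_i$, and let $K_g\in\C$ be the result of substituting $K_i$ for $g_i$. Consider the Magnus expansion of $g$, a power series in finitely many variables $\xi_i$. Each operator $\varphi_{K_i}-1$ raises degrees, so we may substitute it for $\xi_i$. By Proposition~\ref{artin}, the result is $\varphi_{K_g}$.

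Give $\xi_i$ a weight equal to the degree of $w_{K_i}$. Let $G(\xi)$ be the nonconstant part of lowest weight in the expansion of $g$, and let $n$ be its weight. It is a nonzero polynomial, because the Magnus expansion is injective. By \eqref{expansion},
\[
\varphi_{K_g}=1+G(D_{K_i})+(\text{terms that raise degree by more than }n).
\]
Independence gives $G(D_{K_i})\neq0$. Hence $K_g$ lies in $\Gamma_n$ but not in $\Gamma_{n+1}$. In particular $K_g\notin\M$, which proves the first statement.

If all the weights are one, then $n$ is the largest integer for which $g$ lies in the $n$-th term of the lower central series. This proves the second statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Each $\eta_{K_i}$ is nonzero. So by Proposition~\ref{laurent}, $K_i\notin\M$, the element $w_{K_i}$ has degree one, and
\[
D_{K_i}=\pm\sum_{d\geq1}n_d(K_i)\,D_d.
\]
By Proposition~\ref{freealgebra}, the $D_d$ generate a free associative algebra. By hypothesis, the $D_{K_i}$ are linearly independent linear combinations of its generators. Over $\Q$ they extend to another set of free generators, so they are independent. Proposition~\ref{magnus} now shows that $\mathsf F$ is free on the $K_i$, and that
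\[
\gamma_r\mathsf F\subset\mathsf F\cap\gamma_r\C\subset\mathsf F\cap\Gamma_r=\gamma_r\mathsf F.\qedhere
\]
\end{proof}

\section{Computations}\label{computation}

\subsection{Double twist knots}

Let $\tau$ be rotation by $\pi$ about the vertical axis in $\R^3$. For $a,b\geq1$ we build an invariant knot from four vertical strands, placed at positions $-2,-1,1,2$ along a horizontal line through the axis. From bottom to top:
\begin{enumerate}
\item Join $-2$ to $-1$ and $1$ to $2$ by cups.
\item Give the two middle strands $a$ half twists about the axis.
\item Give the pair at positions $1,2$ a total of $b$ half twists, and do the same to the pair at $-2,-1$, symmetrically under $\tau$.
\item Join $-1$ to $1$ and $-2$ to $2$ by nested caps.
\end{enumerate}
The two caps meet the axis, so $\tau$ is a strong inversion. The caps also join the two twist regions of step (3) end to end. The knot is therefore the two-bridge knot with one twist region of $a$ crossings and one of $2b$ crossings. We write $K(a,b)$ for the knot obtained when the twists are chosen to make the diagram alternating. It is defined up to mirror image, which only changes the sign of $\eta$. We set $W_m=K(m,1)$.

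\begin{proposition}\label{etatwist}
We have
\[
\eta_{K(a,1)}=\pm\sum_{k=1}^{a}(t^k+t^{-k}-2),\qquad
\eta_{K(a,2)}=\pm(t^a+t^{-a}-2).
\]
\end{proposition}

\begin{proof}
In cylindrical coordinates $(\rho,\theta,z)$, the quotient of the complement of the axis is the product of the half-plane $\{(\rho,z):\rho>0\}$ with $\R/\Z$. The height in the infinite cyclic cover is $\theta/\pi$. We apply Lemma~\ref{formula} to the projection of $e$ to the half-plane.

This projection is a hairpin. Its two legs start at $\rho=1$ and $\rho=2$ and are joined at the bottom. They cross once in each half twist of step (3), and then run to the axis without further crossings. So there are $b$ double points $z_1,\dots,z_b$.

Step (2) does not show in the projection, but it changes the height of the inner leg by $a$. Reversing $\theta$ if necessary, which changes only the overall sign, we may assume that this leg is raised. In step (3) it passes alternately on one side and on the other side of the second leg. Hence
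\[
\delta(z_j)=a+(-1)^{j-1}\sigma\varepsilon,
\]
where $0<\varepsilon<1$, and where $\sigma=\pm1$ depends only on the relative handedness of the twists in steps (2) and (3). The raised leg is the overstrand at every double point, and it moves alternately outward and inward. So the signs alternate: $\epsilon(z_j)=(-1)^{j-1}\epsilon(z_1)$.

For $b=2$, Lemma~\ref{formula} gives $n_a=\pm1$, and $n_k=0$ for all other $k\geq1$. For $b=1$ it gives $n_k=\epsilon(z_1)$ when $1\leq k<a+\sigma\varepsilon$, and $n_k=0$ for larger $k$.

It remains to find $\sigma$. When $a=b=1$, the nonalternating choice of twists gives the unknot. Its strong inversion is standard \cite{Mar}, so $n_1=0$. Thus $\sigma=-1$ for the nonalternating choice, and $\sigma=+1$ for the alternating one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{twist}]
The polynomial $\eta_{W_m}$ has degree $m$, so these polynomials are linearly independent. The knots $K(4,1)$ and $K(2,2)$ are both $6_1$, up to mirror image. Their polynomials have degrees $4$ and $2$, so they carry the two different strong inversions of $6_1$. Both statements now follow from Theorem~\ref{main}.
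\end{proof}

\begin{example}
For the trefoil $D_{W_1}=\pm D_1$, and for the figure-eight knot $D_{W_2}=\pm(D_1+D_2)$. By Lemma~\ref{top},
\[
\lead(D_1D_2u_0)=(3,2,0),\qquad \lead(D_2D_1u_0)=(3,1,0).
\]
So the word $u_3u_2u_0$ has coefficient $\pm1$ in $\varphi_L(u_0)$, where $L$ is the commutator of $W_1$ and $W_2$. The underlying knot of $L$ is ribbon and $\eta_L=0$, but this coefficient shows that $L$ is not equivariantly slice.
\end{example}

\section{The structure of the group}\label{structuresec}

We use two facts about a free monoid \cite[Chapter 1]{Lot}. Two elements commute exactly when they are powers of a common element. Two elements that do not commute freely generate a free submonoid. Combining the second fact with Propositions~\ref{freealgebra} and \ref{magnus}, we obtain the following.

\begin{lemma}\label{pair}
Let $K,K'\notin\M$. If $c(K)$ and $c(K')$ do not commute in $\Z^*$, then $K$ and $K'$ freely generate a free group that injects into $\C/\M$.\qed
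\end{lemma}

\begin{proof}[Proof of Theorem~\ref{general}]
By Propositions~\ref{laurent} and \ref{etatwist}, $c(W_m)$ is the one-term sequence $(m)$. It commutes with $c(K)$ only if $c(K)=(m,\dots,m)$. This holds for at most one $m$, and Lemma~\ref{pair} applies to all the others.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{structure}]
(1) Suppose that a normal subgroup contains some $K\notin\M$. Choose $m$ as in Theorem~\ref{general}. The subgroup then contains $K$ and $W_mKW_m^{-1}$, and these generate a free group of rank two.

(2) Let $\mathsf F$ be the free group on the twist knots. By Theorem~\ref{main}, the group $\gamma_r\mathsf F/\gamma_{r+1}\mathsf F$ injects into $\gamma_r\C/\gamma_{r+1}\C$, and it is free abelian of infinite rank.

For the derived series, put $r=2^k$. Divide the twist knots into infinitely many disjoint sets of size $r$. From each set form a balanced $k$-fold iterated commutator, which lies in the $k$-th derived subgroup $\C^{(k)}$. These commutators are linearly independent in $\gamma_r\mathsf F/\gamma_{r+1}\mathsf F$. Hence they are linearly independent modulo $\gamma_{r+1}\C$, which contains $\C^{(k+1)}$.

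(3) Let $S$ be a finite set of nontrivial elements of $\C/\M$. By Theorem~\ref{general}, there is a single $m$ such that $\langle g,W_m\rangle$ is the free product $\langle g\rangle*\langle W_m\rangle$ for every $g\in S$. This is the property $P_{\mathrm{nai}}$ of Bekka, Cowling and de la Harpe, who proved that it implies simplicity of the reduced $C^*$-algebra \cite{BCH}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{stringlinks}]
We showed that the automorphisms $\varphi_{W_m}$ freely generate a free group. By Remark~\ref{theta}, so do the quotient $\theta$-curves of the $W_m$ in the cobordism group of $\theta$-curves.

A two-component string link in $D^2\times I$ determines three strands in $S^2\times I$, by adding a trivial strand in the complementary cylinder. This defines a homomorphism from the string link concordance group to the cobordism group of $\theta$-curves. It is onto, because the exterior of a single strand in $S^2\times I$ is $D^2\times I$. Any lifts of the free generators generate a free group.
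\end{proof}

The same method finds a free group in any subgroup whose leading derivations fail to commute.

\begin{proposition}\label{tits}
Let $K,K'\notin\M$, and suppose that $[D_K,D_{K'}]\neq0$. Then one of the pairs $\{K,K'\}$ and $\{K,[K,K']\}$ freely generates a free group of rank two.
\end{proposition}

\begin{proof}
By Lemma~\ref{pair}, we may assume that $c(K)$ and $c(K')$ are powers of a sequence $c$ that is not itself a proper power. Write $c(K)c(K')=c^n$ and $L=[K,K']$. By \eqref{expansion}, $L\notin\M$ and $D_L=[D_K,D_{K'}]$.

By Lemma~\ref{top}, the elements $D_KD_{K'}u_0$ and $D_{K'}D_Ku_0$ have the same leading word with the same coefficient. This word ends in $0$ and has difference sequence $c^n$. It cancels in $D_Lu_0$. The leading word of $D_Lu_0$ has the same length and also ends in $0$, so it has a different difference sequence. Thus $c(L)$ has the same length as $c^n$ and is not equal to it. It is therefore not a power of $c$, and it does not commute with $c(K)$. Now apply Lemma~\ref{pair} to $K$ and $L$.
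\end{proof}

\begin{remark}
Our arguments are homological and say nothing about $\M$ itself. This subgroup contains the knots $K\#K^r$ with the inversion that switches the two summands, since their quotients are trivial $\theta$-curves with a local knot tied in $e$. The Floer-theoretic action of this inversion is computed in \cite{Mal,DMS}. It would be interesting to know whether Floer homology can detect noncommutativity where Milnor invariants vanish.
\end{remark}

\begin{question}
Does $\M$ contain a nonabelian free group? Is there such a group consisting of knots that are equivariantly slice in the topological category?
\end{question}

\end{document}
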